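\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{url}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}


\begin{document}

\title[Lattice trees and the square condition]{Lattice trees violate the square condition in all dimensions up to eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that if the critical square diagram of lattice trees on $\Z^d$ is finite, then the paths of
length at most $t$ in these trees have mean square displacement at most $t(\log t)^{o(1)}$. We deduce that the square
diagram is infinite for all $d\leq 8$, for nearest-neighbor trees and for every other symmetric model of finite range.
Together with a theorem of Hara and Slade, this shows that sufficiently spread-out lattice trees satisfy the square
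condition if and only if $d>8$.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega$ be a finite nonempty subset of $\Z^d\setminus\{0\}$ so that $\Omega=-\Omega$, and let us join $x,y\in\Z^d$
by an edge if $x-y\in\Omega$. A {\em lattice tree} is a finite, connected subgraph of this graph that has no cycles.
If $\Omega$ consists of the $2d$ unit vectors, then we speak of {\em nearest-neighbor} trees. For example, if $d=2$,
then up to translation, there are 1, 2, 6 and 22 nearest-neighbor trees on one, two, three and four vertices.
An introduction to the subject can be found in the book \cite{slade}.

Let $e(T)$ be the number of edges of $T$, and let $z_c$ be the radius of convergence of the power series
$\sum_{T\ni 0}z^{e(T)}$. The critical {\em two-point function} and the critical {\em square diagram} are
\[G(x)=\sum_{T\ni 0,x}z_c^{e(T)},\qquad S=\sum_{x,y,u\in\Z^d}G(x)G(y-x)G(u-y)G(u).\]
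We say that the {\em square condition} holds if $S<\infty$.

In 1979, Lubensky and Isaacson \cite{lubensky} predicted that the upper critical dimension of lattice trees is eight.
That is, the requirement that a tree cannot run into itself should be irrelevant on large scales exactly when $d>8$.
The square condition is the standard rigorous criterion for this. It goes back to Bovier, Fr\"ohlich and Glaus
\cite{bovier}, and to Tasaki and Hara \cite{tasaki}, and it implies that the generating function of trees with two marked
vertices is of order $(z_c-z)^{-1/2}$ near $z_c$, just as for plane trees. Hara and Slade \cite{haraslade} verified the condition
for nearest-neighbor trees when $d$ is large, and for sufficiently spread-out trees when $d>8$. Fitzner and
van der Hofstad \cite{fitzner} reached $d\geq 16$ in the nearest-neighbor case, and a new approach to spread-out models
was recently given in \cite{markar}.

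The other half of the prediction is that the square condition fails if $d\leq 8$. For $d\leq 4$, this follows from the
trivial fact that a path of length $t$ covers a distance of order at most $t$, as we will see in Section \ref{secwhy}.
To our knowledge, no proof was known for $5\leq d\leq 8$. The difficulty is that the paths in a lattice tree could
conceivably be so stretched out that the tree is thin, and $S$ is finite, even in these dimensions.

In this paper, we prove that $S=\infty$ {\em for all $d\leq 8$ and all $\Omega$}. This includes the borderline case
$d=8$, in which the divergence is expected to be only logarithmic.

Our main tool is Theorem \ref{diffusive}, which holds in every dimension. It says that the square condition itself
prevents paths from being stretched out. If we cut a tree along the path between two marked vertices, then we get
two trees that are not independent, since they must avoid each other. In Section \ref{secjoin}, we show that a positive
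proportion of all pairs of trees can be merged into one tree by a change of bounded size. In Section \ref{seclong}, we
use this to assign bounded weights to the cuts, so that after a weighted cut, the two parts {\em are} almost independent.
Their mean square displacements then add up, which leads to the diffusive bound. We do not assume that $S$ is small, and
we do not use the lace expansion. The main result is deduced in Section \ref{secwhy}, and it is combined with the known
results in high dimensions in Section \ref{broader}.

\section{Preliminaries} \label{secprelim}

The following fact is well-known \cite{bovier, tasaki}. We include its short proof.

\begin{proposition} \label{infinite} The equality $\sum_x G(x)=\infty$ holds. \end{proposition}

\begin{proof} Let $|T|$ be the number of vertices of $T$, and let $\chi_n(z)$ be the sum of $|T|z^{e(T)}$ over all
$T\ni 0$ with $|T|\leq n$. If $x,y\in T$, then the three paths between $0$, $x$ and $y$ have a unique common vertex $u$,
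and $T$ is the union of three edge-disjoint trees that join $u$ to $0$, to $x$, and to $y$. Therefore,
$z\chi_n'(z)\leq \chi_n(z)^3$, that is, $(\chi_n^{-2})'\geq -2/z$. If $\sum_xG(x)=\sup_n\chi_n(z_c)$ were finite, then
$\sup_n\chi_n(z)$ would be finite for some $z>z_c$, contradicting the definition of $z_c$.
\end{proof}

{\em From now on, until the end of Section \ref{seclong}, we assume that $S<\infty$.} In particular,
$G(x)\leq G(0)<\infty$. As $G(x)=G(-x)$, we have $S=\|G*G\|_2^2$, where $*$ denotes convolution on $\Z^d$.
The letters $c$ and $C$ denote positive constants that may change from line to line. They, and the constants in the
$O$-notation, depend on $d$ and $\Omega$ only.

It will be convenient to encode trees by words. A {\em link} is a pair $(R,v)$, where $R$ is a lattice tree containing
$0$, and $v\in\Omega$. Its weight is $z_c^{e(R)+1}$. The total weight of all links is $z_c|\Omega|G(0)$, which is finite.
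A {\em word} is a finite, possibly empty, sequence of links $\gamma=(R_1,v_1)\cdots(R_n,v_n)$. Its length is $|\gamma|=n$,
its weight $w(\gamma)$ is the product of the weights of its links, and its displacement is $X(\gamma)=v_1+\cdots+v_n$.
The $i$th {\em root} of $\gamma$ is $v_1+\cdots+v_{i-1}$, and the $i$th {\em rib} of $\gamma$ is the translate of $R_i$ by
that root. We call $\gamma$ {\em valid} if its ribs are pairwise vertex-disjoint.

If we join the consecutive roots of a valid word of length $n\geq 1$ by edges, then we get a tree $T$. This is a bijection
from such words onto the triples $(T,y,v_n)$, where $T\ni 0$, and $y$ is a vertex at distance $n-1$ from $0$ in $T$. The
word corresponding to $(T,y,v_n)$ has weight $z_c^{e(T)+1}$ and displacement $y+v_n$.

\begin{example} Let $T$ consist of the three edges joining $(1,0)$ to $(0,0)$, $(1,1)$ and $(2,0)$, and let $y=(2,0)$.
Then $n=3$, the first and last ribs are single vertices, and the second rib is a vertical edge.
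\end{example}

Let $\Gamma_n(x)$ be the total weight of valid words of length $n$ and displacement $x$, let $a_n=\sum_x\Gamma_n(x)$,
and let $\Gamma=\sum_{n\geq 0}\Gamma_n$. Let $J$ be $z_c$ times the indicator function of $\Omega$. Our bijection shows
that $\Gamma=\delta_0+G*J$. As any string of consecutive links of a valid word is valid, we have the pointwise inequality
\begin{equation} \label{submult} \Gamma_{n+n'}\leq \Gamma_n*\Gamma_{n'}. \end{equation}

If $\gamma_1$ and $\gamma_2$ are valid, then their concatenation $\gamma_1\gamma_2$ need not be. We say that the pair
$(\gamma_1,\gamma_2)$ has a {\em collision of type} $(p,q)$ if in $\gamma_1\gamma_2$, the $p$th rib of $\gamma_1$, counted
from the end, meets the $q$th rib of $\gamma_2$. A {\em loop} is a pair $(P,Q)$ of nonempty valid words that has a collision
of type $(|P|,|Q|)$. Its weight is $w(P)w(Q)$. So if there is a collision of type $(p,q)$, then the last $p$ links of
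$\gamma_1$ and the first $q$ links of $\gamma_2$ form a loop.

\begin{proposition} \label{basic} The following statements hold.
\begin{enumerate}
\item We have $1\leq a_n\leq C(n+1)^d$ for all $n\geq 0$.
\item The functions $G*\Gamma$ and $\Gamma*\Gamma$ are square summable.
\item The total weight of all loops is finite.
\end{enumerate}
\end{proposition}

\begin{proof} The upper bound in (1) holds since $\Gamma$ is bounded, and $\Gamma_n$ vanishes outside a ball of radius
$Cn$. By \eqref{submult}, we have $a_{n+n'}\leq a_na_{n'}$. So if $a_n<1$ for some $n$, then $\sum_n a_n<\infty$, contradicting
Proposition \ref{infinite}. Statement (2) follows from the inequality $\Gamma\leq G*(\delta_0+J)$.

To prove (3), let $P_1$ be $P$ without its first link, and let $Q_1$ be $Q$ without its last link. Summing over the two
omitted links, and over a common vertex of their ribs, we see that the loops with given $P_1$ and $Q_1$ have total weight
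at most
\begin{equation} \label{loopbound} w(P_1)w(Q_1)\,h\bigl(X(P_1)+X(Q_1)\bigr),\qquad\text{where } h=\|J\|_1\,J*G*G. \end{equation}
The sum of these numbers is $\sum_xh(x)(\Gamma*\Gamma)(x)$, which is finite by the Cauchy--Schwarz inequality.
\end{proof}

\section{Joining two words} \label{secjoin}

Let $\ell$ be a positive integer, and let $\alpha$ and $\beta$ be valid words. Let $\mathcal F(\alpha,\beta)$ be the set of
pairs $(\mu,\nu)$ of words so that $|\mu|<\ell$ and $|\nu|<\ell$, and both $\alpha\mu$ and $\nu\beta$ are valid. The weight of
such a pair is $w(\mu)w(\nu)$. We define three numbers, all of which also depend on $\ell$.
\begin{itemize}
\item $F(\alpha,\beta)$ is the total weight of $\mathcal F(\alpha,\beta)$.
\item $Z(\alpha,\beta)$ is the total weight of those pairs in $\mathcal F(\alpha,\beta)$ for which $\alpha\mu\nu\beta$ is valid.
\item $N(\alpha,\beta)$ is the total weight of those pairs in $\mathcal F(\alpha,\beta)$ for which $(\alpha\mu,\nu\beta)$ has a
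collision that involves a rib of $\alpha$ or a rib of $\beta$.
\end{itemize}

In the next proof, long collisions are controlled by the tail of a convergent diagram, and short ones are repaired by hand.
That idea is due to Aizenman and Newman \cite{aizenman}, who used it for percolation; see \cite{tasaki} for trees.
What we need here is that the resulting inequality is uniform in $\alpha$ and $\beta$.

\begin{lemma} \label{join} There is a constant $K_0\geq 1$ so that for all $\ell$, $\alpha$ and $\beta$, the inequality
\[F(\alpha,\beta)\leq K_0Z(\alpha,\beta)+2N(\alpha,\beta)\] holds.
\end{lemma}

\begin{proof} By Proposition \ref{basic}, we can fix $r$ so that the loops with $|PQ|>r$ have total weight at most $1/4$.
The valid words of length at most $r$ have finite total weight. So we can declare finitely many of them {\em light},
and all others {\em heavy}, so that the heavy ones have total weight at most $1/8$.

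Let us omit the arguments $\alpha$ and $\beta$ from the notation. If we delete a suffix of $\mu$ and a prefix of $\nu$ from
a pair in $\mathcal F$, then we get a pair in $\mathcal F$. Therefore, the pairs in which a suffix of $\mu$ and a prefix of
$\nu$ form a loop of length more than $r$ have total weight at most $F/4$. For the same reason, the pairs in which $\mu$ has a
heavy suffix, or $\nu$ has a heavy prefix, have total weight at most $F/4$. Let us discard all these pairs, and also those
counted by $N$. The remaining pairs have total weight at least $F/2-N$. It suffices to show that their total weight is at
most $CZ$.

Let $(\mu,\nu)$ be a remaining pair. If $\alpha\mu\nu\beta$ is valid, then this pair is counted by $Z$. Otherwise, write
$\mu=\mu_0\mu'$ and $\nu=\nu'\nu_0$, where $|\mu'|=\min(r,|\mu|)$ and $|\nu'|=\min(r,|\nu|)$. Then $\mu'$ and $\nu'$ are light
and nonempty, and every collision of $(\alpha\mu,\nu\beta)$ is between a rib of $\mu'$ and a rib of $\nu'$.

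The ribs of $\mu'\nu'$, together with the edges between consecutive roots, form a connected graph. This graph contains a
path of length less than $|\mu'\nu'|$ from the first root to the last one. Extend that path to a spanning tree. This
tree, the last root, and the vector of the last link of $\nu'$ encode a valid word $\omega$ with $|\omega|\leq|\mu'\nu'|$.
Cut it as $\omega=\omega'\omega''$ so that $|\omega'|\leq|\mu'|$ and $|\omega''|\leq|\nu'|$. We make these choices once and for
all for each $(\mu',\nu')$.

The words $\omega$ and $\mu'\nu'$ have the same displacement, and their ribs cover the same set of vertices. So
$\alpha\mu_0\omega\nu_0\beta$ is valid, and the pair $(\mu_0\omega',\omega''\nu_0)$ is counted by $Z$. For fixed $(\mu',\nu')$, the map
\[(\mu_0\mu',\nu'\nu_0)\mapsto(\mu_0\omega',\omega''\nu_0)\]
is an injection that multiplies all weights by the same positive number. As there are only finitely many pairs of light
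words, our claim is proved.
\end{proof}

For real $t\geq 1$, let us set
\[V(t)=\sum_{n\leq t}\sum_x|x|^2\Gamma_n(x),\qquad L(t)=1+\sup_{1\leq u\leq t}\frac{V(u)}{u^2},\]
where $|x|$ is the Euclidean norm. The next lemma and Proposition \ref{basic} show that the valid words of length at most $t$
have total weight of order $t$. So $L(t)$ measures by how much their mean square displacement exceeds that of a random walk.

\begin{lemma} \label{apriori} For all $t\geq 1$ and $r\geq 1$, we have $L(rt)\leq Cr^CL(t)$, and
\begin{equation} \label{killed} \sum_{n\geq 0}e^{-n/t}a_n\leq Ct,\qquad \sum_{n\geq 0}e^{-n/t}\sum_x|x|^2\Gamma_n(x)\leq Ct^2L(t). \end{equation}
\end{lemma}

\begin{proof} Let $b(\ell)=a_0+\cdots+a_{\ell-1}$. If $\alpha$ and $\beta$ are empty, then $N=0$, so Lemma \ref{join} yields
$b(\ell)^2\leq K_0\ell\, b(2\ell)$. In other words, $y(\ell)=b(\ell)/(2K_0\ell)$ satisfies $y(2\ell)\geq y(\ell)^2$. If $y(\ell)>1$
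held for some $\ell$, then $b$ would grow exponentially, contradicting Proposition \ref{basic}. So $b(\ell)\leq 2K_0\ell$, which implies the
first inequality in \eqref{killed}.

Let $u$ be a positive integer. Every integer $n\in(u,2u]$ is an ordered sum of three integers from $[0,u]$ in at least $u^2/2$ ways.
So \eqref{submult} gives
\[V(2u)-V(u)\leq \frac{2}{u^2}\cdot 9\,V(u)\,b(u+1)^2\leq CV(u).\]
Therefore, $L(2t)\leq CL(t)$, and so $L(rt)\leq Cr^CL(t)$. Finally, the second sum in \eqref{killed} is at most
$\sum_{i\geq 1}e^{1-i}V(it)\leq Ct^2L(t)$.
\end{proof}

We will also need a finer version of the bound on loops. The {\em scale} of a loop $(P,Q)$ is the integer $j\geq 1$ for which
$2^j\leq|PQ|<2^{j+1}$. Let $\Theta_t=\sum_{t<n\leq 2t}\Gamma_n$.

\begin{lemma} \label{scales} There are nonnegative numbers $\sigma_1,\sigma_2,\dots$ with a finite sum so that for all $j$,
\[\sum w(P)w(Q)\leq C\sigma_j,\qquad \sum w(P)w(Q)\,|X(PQ)|^2\leq C\sigma_j2^jL(2^j),\]
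where both sums are taken over all loops of scale $j$.
\end{lemma}

\begin{proof} For $j\leq 4$, we can take $\sigma_j=1$. For $j\geq 5$, let $u=2^j$, let $\Theta=\Theta_{u/16}$, and let
$\sigma_j=\|G*\Theta\|_2^2$. As all our functions are nonnegative, $\sum_{j\geq 5}\sigma_j\leq\|G*\Gamma\|_2^2<\infty$. By the
Cauchy--Schwarz inequality, the function $h$ of \eqref{loopbound} satisfies
\begin{equation} \label{supbound} \|h*\Theta*\Theta\|_\infty\leq C\sigma_j. \end{equation}

In a loop of scale $j$, we have $u-2\leq|P_1|+|Q_1|<2u$, so one of $P_1$ and $Q_1$ has length at least $3u/8$. There are
$(u/16)^3$ ways to cut three consecutive pieces with lengths in $(u/16,u/8]$ off the front of that word. Setting
$\Xi=\sum_{n\leq 2u}\Gamma_n$, we get from \eqref{submult} that
\begin{equation} \label{five} \sum_{u-2\leq n+n'<2u}\Gamma_n*\Gamma_{n'}\leq Cu^{-3}\,\Theta*\Theta*\Theta*\Xi*\Xi. \end{equation}
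Each of the five factors on the right is symmetric, and by Lemma \ref{apriori}, it has total mass at most $Cu$, and second
moment at most $Cu^2L(u)$.

By \eqref{loopbound}, our first sum is at most the inner product of $h$ with \eqref{five}. Apply \eqref{supbound} to two of
the factors $\Theta$, and sum out the other three factors. This gives the bound $C\sigma_j$.

For the second sum, note that $|X(PQ)|^2\leq C(1+|X(P_1)+X(Q_1)|^2)$, and that
$|x_1+\cdots+x_5|^2\leq 5\sum_i|x_i|^2$. So we get five further terms, in each of which one factor of \eqref{five} is multiplied
by $|x|^2$. In each of them, at least two factors $\Theta$ are unchanged, and we apply \eqref{supbound} to those. The other three
factors contribute at most $Cu^4L(u)$, which completes the proof.
\end{proof}

\section{Cutting long words} \label{seclong}

In the last section, we saw that $Z$ and $F$ are comparable as long as $N$ is small. Now we multiply $Z$ by a bounded factor that makes
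it almost {\em equal} to $F$. It is important that this factor depend only on links close to the cut.

Let $K=2K_0$. If $\alpha$ and $\beta$ are valid words of length at least $\ell$, then let $\bar\alpha$ consist of the last
$\ell$ links of $\alpha$, let $\bar\beta$ consist of the first $\ell$ links of $\beta$, and let
\[\kappa(\alpha,\beta)=\min\left(K,\frac{F(\bar\alpha,\bar\beta)}{Z(\bar\alpha,\bar\beta)}\right),\]
which we read as $K$ if the denominator is zero. If $\alpha$ or $\beta$ is shorter than $\ell$, then let $\kappa(\alpha,\beta)=1$.
In all cases, $1\leq\kappa\leq K$.

Let $E(\alpha,\beta)$ be the total weight of the pairs $(\mu,\nu)$ of valid words shorter than $\ell$ for which $(\alpha,\mu)$ has
a collision of some type $(p,q)$ with $p>\ell$, or $(\nu,\beta)$ has one with $q>\ell$.

\begin{lemma} \label{kappa} If $\alpha$ and $\beta$ are valid words of length at least $\ell$, then
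\[|\kappa(\alpha,\beta)Z(\alpha,\beta)-F(\alpha,\beta)|\leq C\bigl(N(\alpha,\beta)+E(\alpha,\beta)\bigr).\]
\end{lemma}

\begin{proof} We omit the arguments $(\alpha,\beta)$, and write $\bar F$, $\bar Z$ and $\bar N$ for the values at
$(\bar\alpha,\bar\beta)$. If $\bar F\leq K\bar Z$, then $\kappa\bar Z=\bar F$. Otherwise, Lemma \ref{join} gives
$\bar F\leq \bar F/2+2\bar N$. In both cases, $0\leq\bar F-\kappa\bar Z\leq 4\bar N$.

We have $\mathcal F(\alpha,\beta)\subseteq\mathcal F(\bar\alpha,\bar\beta)$, and all pairs in the difference of these two sets are counted by $E$.
So $0\leq \bar F-F\leq E$, and $\bar N\leq N+E$. If a pair in $\mathcal F(\alpha,\beta)$ is counted by $\bar Z$ but not by $Z$,
then $\mu\nu$ is valid while $\alpha\mu\nu\beta$ is not, so that pair is counted by $N$. Therefore, $0\leq\bar Z-Z\leq N+E$. Our claim
follows from these inequalities.
\end{proof}

For valid words $\gamma_1$ and $\gamma_2$, let $\gamma_1^{(i)}$ be $\gamma_1$ without its last $i$ links, and let
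$\gamma_2^{(i')}$ be $\gamma_2$ without its first $i'$ links. If there are not enough links to delete, then the result is the empty word.
The {\em weighted length} of a valid word $\gamma$ is
\begin{equation} \label{clock} M_\ell(\gamma)=\sum_{\gamma=\gamma_1\gamma_2}\frac{1}{\ell^2}\sum_{i,i'=0}^{\ell-1}
\kappa\bigl(\gamma_1^{(i)},\gamma_2^{(i')}\bigr), \end{equation}
where the outer sum is over all $|\gamma|+1$ cuts of $\gamma$. Each cut contributes a number in $[1,K]$ that depends only on the
$2\ell$ links before it and the $2\ell$ links after it. Therefore, if $\gamma\gamma'$ is valid, then
\begin{equation} \label{additive} |M_\ell(\gamma\gamma')-M_\ell(\gamma)-M_\ell(\gamma')|\leq 4K\ell. \end{equation}

We are going to count words by weighted length, with a value of $\ell$ that is slightly smaller than the typical length of the
words being counted. For small $s>0$, set
\[t=\frac1s,\qquad \ell=\ell(s)=\left\lceil\frac{t}{(\log t)^4}\right\rceil,\qquad \eta=\eta(s)=\frac{1}{(\log t)^2}.\]
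Fix $s_0<1/e$ so that $\ell\leq 2\eta^2t$ and $2\ell\leq t$ hold for all $s\leq s_0$. For such $s$, and for valid $\gamma$, let
\[H_s(\gamma)=\int_0^sM_{\ell(u)}(\gamma)\,du,\qquad w_s(\gamma)=w(\gamma)e^{-H_s(\gamma)}.\]
Then
\begin{equation} \label{Hbounds} s(|\gamma|+1)\leq H_s(\gamma)\leq Ks(|\gamma|+1). \end{equation}
As $\int_0^s\ell(u)\,du\leq(\log t)^{-3}$, inequality \eqref{additive} shows that if $\gamma\gamma'$ is valid, then
\begin{equation} \label{Hadd} H_s(\gamma\gamma')=H_s(\gamma)+H_s(\gamma')+O(\eta). \end{equation}

Our two generating functions are
\[\chi(s)=\sum_\gamma w_s(\gamma),\qquad \Phi(s)=\sum_\gamma w_s(\gamma)|X(\gamma)|^2,\]
where the sums are over all valid words. It follows from \eqref{killed}, \eqref{Hbounds}, and the inequality $a_n\geq 1$ that
\begin{equation} \label{sizes} ct\leq\chi(s)\leq Ct,\qquad cV(t)\leq\Phi(s)\leq Ct^2L(t). \end{equation}
By Tonelli's theorem, $\chi$ and $\Phi$ are locally absolutely continuous on $(0,s_0]$, and for almost all $s$, they can be
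differentiated term by term. Finally, let
\[\varepsilon(s)=\eta(s)+\sum_{j\geq 1}\sigma_j\min\left(1,\frac{2^j}{\ell(s)},\frac{1}{2^js}\right).\]

\begin{lemma} \label{ode} For almost all $s\in(0,s_0]$, the inequalities
\[|\chi'+\chi^2|\leq C\varepsilon t^2\qquad\text{and}\qquad|\Phi'+2\Phi\chi|\leq C\varepsilon t^3L(t)\] hold.
\end{lemma}

\begin{proof} We prove the two inequalities at the same time. For the first one, let $f(x)=1$ and $\Lambda=1$. For the second
one, let $f(x)=|x|^2$ and $\Lambda=tL(t)$. Consider the sums
\[I=\sum_\gamma w_s(\gamma)M_\ell(\gamma)f(X(\gamma)),\qquad I_0=\sum_{\gamma_1,\gamma_2}w_s(\gamma_1)w_s(\gamma_2)f(X(\gamma_1\gamma_2)),\]
where $\gamma$, $\gamma_1$ and $\gamma_2$ are valid, but $\gamma_1\gamma_2$ need not be. In the first case, $I=-\chi'$ and
$I_0=\chi^2$. In the second case, $I=-\Phi'$ and $I_0=2\Phi\chi$. Indeed, the reflection $x\mapsto-x$ preserves validity and
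$w_s$, so $\sum_\gamma w_s(\gamma)X(\gamma)=0$. Therefore, we have to show that $I-I_0=O(\varepsilon t^2\Lambda)$.

By \eqref{clock}, the sum $I$ is $\ell^{-2}$ times a sum over quadruples $(\gamma_1,\gamma_2,i,i')$. We write $I_0$ in the same
way, with a summand that does not depend on $i$ and $i'$. We now compare these two sums in three steps.

First, we remove the terms in which $\gamma_1^{(i)}$ or $\gamma_2^{(i')}$ is shorter than $\ell$. In such a term, $\gamma_1$ or
$\gamma_2$ is shorter than $2\ell$. By \eqref{killed} and \eqref{Hbounds}, these terms contribute
$O(\ell t\Lambda)=O(\eta t^2\Lambda)$ to either sum. In all other terms, we can write $\gamma_1=\alpha\mu$ and $\gamma_2=\nu\beta$,
where $|\mu|=i$ and $|\nu|=i'$, and $\alpha$ and $\beta$ have length at least $\ell$.

Second, we simplify the way in which the remaining terms depend on $\mu$ and $\nu$. Let
\[W=\ell^{-2}w_s(\alpha)w(\mu)w(\nu)w_s(\beta),\qquad U=X(\alpha)+X(\beta),\qquad Y=X(\mu)+X(\nu).\]
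By \eqref{Hbounds} and \eqref{Hadd}, the weights $\ell^{-2}w_s(\alpha\mu\nu\beta)$ occurring in $I$, and the weights
$\ell^{-2}w_s(\alpha\mu)w_s(\nu\beta)$ occurring in $I_0$, are equal to $(1+O(\eta))W$. If we sum over {\em all} quadruples of valid
words $\alpha,\mu,\nu,\beta$ with $|\mu|,|\nu|<\ell$, then \eqref{killed} gives
\begin{equation} \label{moments} \sum Wf(U)\leq Ct^2\Lambda,\qquad \sum W|Y|^2\leq Ct^2\ell L(t)\leq C\eta^2t^3L(t). \end{equation}
As $|U+Y|^2=|U|^2+2U\cdot Y+|Y|^2$, the Cauchy--Schwarz inequality and \eqref{moments} show that replacing the weights by $W$,
and $f(U+Y)$ by $f(U)$, changes either sum by $O(\eta t^2\Lambda)$. After that, we can carry out the summation over $\mu$ and
$\nu$, to get
\[I-I_0=\frac{1}{\ell^2}\sum_{|\alpha|,|\beta|\geq\ell}w_s(\alpha)w_s(\beta)f(U)
\bigl(\kappa(\alpha,\beta)Z(\alpha,\beta)-F(\alpha,\beta)\bigr)+O(\eta t^2\Lambda).\]

Third, we apply Lemma \ref{kappa}. It remains to bound $\sum Wf(U)$ over the quadruples for which $(\mu,\nu)$ is counted by
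$N(\alpha,\beta)$ or by $E(\alpha,\beta)$. Note that $|U|^2\leq 2|U+Y|^2+2|Y|^2$, and that the contribution of $|Y|^2$ is
negligible by \eqref{moments}. Furthermore, $s|\mu\nu|\leq 1$. So it suffices to bound the sum of
\begin{equation} \label{summand} \ell^{-2}\,w(\alpha\mu\nu\beta)\,e^{-s|\alpha\mu\nu\beta|}\,f(X(\alpha\mu\nu\beta)) \end{equation}
over these quadruples. We claim that this sum is at most
\begin{equation} \label{loopsum} Ct^2\sum_{\text{loops }(P,Q)}w(P)w(Q)\,e^{-s|PQ|}\min\left(1,\frac{|PQ|}{\ell}\right)
\bigl(\Lambda+f(X(PQ))\bigr). \end{equation}

If $(\mu,\nu)$ is counted by $N$, then $\alpha\mu=AP$ and $\nu\beta=QB$, where $A$ and $B$ are valid, $(P,Q)$ is a loop, and
$|P|>|\mu|$ or $|Q|>|\nu|$. Given $A$, $P$, $Q$ and $B$, there are at most $\ell^2\min(1,|PQ|/\ell)$ possibilities for the
lengths of $\mu$ and $\nu$. Summing over $A$ and $B$ by \eqref{killed}, we get the bound \eqref{loopsum}.

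If $(\mu,\nu)$ is counted by $E$, then let us assume that the collision is between $\alpha$ and $\mu$, the other case being
analogous. Then $\alpha=AP$ and $\mu=QB$, where $A$ and $B$ are valid, and $(P,Q)$ is a loop with $|PQ|>\ell$. We use \eqref{killed} again.
The sums over $A$ and $\beta$ give a factor of order $t^2$. The words $B$ and $\nu$ are shorter than $\ell$, so the sums over them
give a factor of order $\ell^2$, which cancels the factor $\ell^{-2}$ in \eqref{summand}. Inserting the squared displacement of
any of these four words multiplies the bound by at most $CtL(t)$. So we get \eqref{loopsum} in this case as well.

Now let us group the loops in \eqref{loopsum} by scale, and apply Lemma \ref{scales}. By Lemma \ref{apriori}, we have
$2^jL(2^j)\leq C(1+2^js)^C\,tL(t)$. So \eqref{loopsum} is at most
\[Ct^2\Lambda\sum_{j\geq 1}\sigma_j\min(1,2^j/\ell)\,(1+2^js)^Ce^{-2^js}\leq C\varepsilon t^2\Lambda,\]
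and the lemma is proved.
\end{proof}

We are now ready to prove the diffusive bound.

\begin{theorem} \label{diffusive} Let $d\geq 1$, and let us assume that the square condition holds. Then for every $\delta>0$,
the inequality $L(t)\leq(\log t)^\delta$ holds for all sufficiently large $t$.
\end{theorem}

\begin{proof} Let $\rho=\Phi/\chi^2$. Then
\[\rho'=\frac{\Phi'+2\Phi\chi}{\chi^2}-\frac{2\Phi\,(\chi'+\chi^2)}{\chi^3},\]
so Lemma \ref{ode} and \eqref{sizes} show that $|\rho'(s)|\leq C\varepsilon(s)L(1/s)/s$ for almost all $s\leq s_0$. Let
$\rho^*(s)=1+\max_{s\leq u\leq s_0}\rho(u)$. By \eqref{sizes}, we have $L(1/s)\leq C\rho^*(s)$. Therefore,
\[\rho^*(s)\leq\rho^*(s_0)+C\int_s^{s_0}\varepsilon(u)\rho^*(u)\,\frac{du}{u},\]
and Gronwall's inequality yields
\[L(t)\leq C\exp\left(C\int_{1/t}^{s_0}\varepsilon(u)\,\frac{du}{u}\right).\]

It remains to show that the last integral is $o(\log\log t)$. The contribution of $\eta$ is bounded. The coefficient of
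$\sigma_j$ is
\[D_j(t)=\int_{1/t}^{s_0}\min\left(1,\frac{2^j}{\ell(u)},\frac{1}{2^ju}\right)\frac{du}{u}.\]
We have $1/\ell(u)\leq u(\log(1/u))^4$. On the one hand, this shows that for fixed $j$, the function $D_j(t)$ is bounded. On the
other hand, substituting $x=2^ju$, we see that for all $j$,
\[D_j(t)\leq\int_0^\infty\min\left(1,x(\log t)^4,\frac1x\right)\frac{dx}{x}=2+4\log\log t.\]
As $\sum_j\sigma_j<\infty$, dominated convergence gives $\sum_j\sigma_jD_j(t)=o(\log\log t)$, as needed.
\end{proof}

\section{Why the square diagram is not finite} \label{secwhy}

The main result of the paper follows, since in low dimensions, diffusive paths do not have enough room.

\begin{theorem} \label{main} Let $d\leq 8$, and let $\Omega$ be any finite nonempty subset of $\Z^d\setminus\{0\}$ so that
$\Omega=-\Omega$. Then the critical square diagram of lattice trees is infinite.
\end{theorem}

\begin{proof} Let us assume that $S<\infty$. Let $t=2^k$. By Proposition \ref{basic}, the function $\Theta_t$ has total mass at
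least $t$, and its second moment is at most $V(2t)\leq 4t^2L(2t)$. So by Markov's inequality, it has mass at least $t/2$ in the ball
$|x|^2\leq 8tL(2t)$. That ball has at most $C(tL(2t))^{d/2}$ lattice points, so the Cauchy--Schwarz inequality gives
\[\|\Theta_t\|_2^2\geq c\,t^{2-d/2}L(2t)^{-d/2}.\]
It follows from \eqref{submult} that
\[\Gamma*\Gamma\geq\sum_{n\geq 0}(n+1)\Gamma_n\geq\sum_{k\geq 0}2^k\Theta_{2^k}.\]
As all these functions are nonnegative, we obtain
\begin{equation} \label{last} \|\Gamma*\Gamma\|_2^2\geq\sum_{k\geq 0}4^k\|\Theta_{2^k}\|_2^2\geq
c\sum_{k\geq 0}\frac{2^{k(8-d)/2}}{L(2^{k+1})^{d/2}}. \end{equation}
By Theorem \ref{diffusive}, we have $L(2^{k+1})\leq k^{1/4}$ for all large $k$. As $d\leq 8$, the $k$th term of the last sum
is then at least $1/k$. So $\Gamma*\Gamma$ is not square summable, contradicting Proposition \ref{basic}.
\end{proof}

Note that the trivial bound $|X(\gamma)|\leq C|\gamma|$ puts all of $\Theta_t$ in a ball of radius $Ct$. The same computation then
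leads to the sum $\sum_k2^{k(4-d)}$, which settles the case $d\leq 4$. For $d\leq 7$, it would be enough to know that
$L(t)=t^{o(1)}$. The logarithmic precision of Theorem \ref{diffusive} is needed in \eqref{last} only when $d=8$.

\section{Broader context: The upper critical dimension} \label{broader}

The {\em spread-out} model of range $r$ is the one in which $\Omega$ consists of all $x\in\Z^d$ with $0<\|x\|_\infty\leq r$.
Hara and Slade \cite{haraslade} proved that for each $d>8$, there exists $r_0(d)$ so that the spread-out model of any range
$r\geq r_0(d)$ satisfies the square condition. Theorem \ref{main} shows that their restriction on $d$ cannot be relaxed.

\begin{theorem} \label{iff} Let $d\geq 1$, and let $r$ be sufficiently large in terms of $d$. Then spread-out lattice trees of
range $r$ on $\Z^d$ satisfy the square condition if and only if $d>8$.
\end{theorem}

\begin{proof} The ``if'' part is the theorem of Hara and Slade, and the ``only if'' part is Theorem \ref{main}. \end{proof}

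So when the upper critical dimension of spread-out lattice trees is defined by the square condition, it is exactly eight, as
predicted in \cite{lubensky}.

Two earlier results in low dimensions are close in spirit to ours. For the Ising model, the role of $S$ is played by the
bubble diagram, and Duminil-Copin and Panis \cite{panis} proved that it diverges in dimensions three and four. Their argument relies on
reflections of random currents. For branched polymers in the continuum, Brydges and Imbrie \cite{brydges} found the exact
critical behavior in dimensions two and three by dimensional reduction. Neither method is known to apply to lattice trees.

\section{Further directions}

The square condition is a sufficient condition for mean-field behavior, so Theorem \ref{main} does not by itself show that the critical
exponents change in low dimensions. For instance, in high dimensions, the number of lattice trees on $n$ vertices, up to
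translation, is asymptotic to a constant times $z_c^{-n}n^{-5/2}$ \cite{haraslade2}. We have not proved that this formula fails for $d\leq 8$.
That would follow from our result if one could show that the formula implies the square condition.

It is also natural to ask for the analogue of Theorem \ref{main} for lattice animals, that is, for connected subgraphs that may
contain cycles. These can be encoded by words too, by cutting them at the edges that separate the two marked vertices. However,
a single link can then have an arbitrarily large displacement, so the proof of Lemma \ref{scales} does not carry over unchanged.

Finally, our proof is indirect, and it does not say how fast the square diagram at $z<z_c$ grows as $z$ approaches $z_c$. One expects
a power of $1/(z_c-z)$ if $d<8$, and a power of its logarithm if $d=8$.

\end{document}
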